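# Finite Cohen–Macaulay type in dimension two, and vector bundles on the moduli stack of elliptic curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a two-dimensional complete Cohen–Macaulay local ring with algebraically closed residue field has finite Cohen–Macaulay type if and only if it is log terminal. This holds in every characteristic, including mixed characteristic. The same method classifies vector bundles on the moduli stack of elliptic curves over $\mathbb Z[1/2]$. There are exactly 28 indecomposables, which answers a question of Meier. At the prime 2 we classify the bundles on which $[-1]$ acts by a scalar and show that the general problem is wild.

## 1. Introduction

### Surface singularities

A Cohen–Macaulay local ring has *finite CM type* if it has finitely many indecomposable maximal Cohen–Macaulay (MCM) modules up to isomorphism. By Herzog [He], Auslander [Au1] and Esnault [Es], a complete complex surface singularity has finite CM type exactly when it is a quotient singularity, or equivalently is log terminal. Their proofs use averaging over a finite group and the local fundamental group. Neither tool suffices in positive or mixed characteristic.

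In positive characteristic the known cases include rational double points [AV], hypersurfaces [GK], linearly reductive quotients (by Herzog's argument) and graded rings [GL, HO]. The possible Auslander–Reiten quivers are described in [RV]. To my knowledge the following general criterion is new.

**Theorem A.** *Let $A$ be a two-dimensional complete Cohen–Macaulay local ring with algebraically closed residue field $k$. It need not contain a field. Then $A$ has finite CM type if and only if it is normal and log terminal. If $A$ is normal but not log terminal, it has at least $|k|$ non-isomorphic indecomposable MCM modules.*

Proposition 4.2 gives the exact number of indecomposables in the log terminal case. Huneke and Leuschke [HL] asked whether a complete isolated singularity of countable CM type must have finite CM type. Theorem A says yes in dimension two, for uncountable algebraically closed residue fields.

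### The moduli stack of elliptic curves

Let $\mathcal M_R$ be the moduli stack of elliptic curves over $R$, with Hodge bundle $\omega$. The Weierstrass coordinate $x$ is defined up to an affine substitution. So the polynomials in $x$ of degree less than $r$ form a vector bundle $\mathcal P_r$. It is an iterated extension of $\mathcal O,\omega^{-2},\dots,\omega^{2-2r}$.

Line bundles on $\mathcal M_R$ were classified by Mumford and by Fulton and Olsson [FO]. The best previous results in higher rank are Meier's [Me]:

- Over $\mathbb Z_{(p)}$ with $p>3$, every bundle is a sum of line bundles.
- Over $\mathbb Z_{(3)}$, every iterated extension of line bundles is a sum of twists of $\mathcal P_1,\mathcal P_2,\mathcal P_3$. (He writes $\mathcal O,E_\alpha,f_*f^*\mathcal O$.)
- Over $\mathbb Z_{(2)}$, there are indecomposable bundles of arbitrarily large rank.

He asked whether *every* vector bundle over $\mathbb Z_{(3)}$ is an iterated extension of line bundles [Me, Question 1.4]. The answer is yes.

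**Theorem B.** *Let $R=\mathbb Z[1/2]$ or $\mathbb Z_{(3)}$. Every vector bundle on $\mathcal M_R$ is a direct sum, with unique multiplicities, of the 28 indecomposable bundles*
$$\omega^m\ \ (0\le m<12),\qquad \mathcal P_2\otimes\omega^m\ \ (0\le m<12),\qquad \mathcal P_3\otimes\omega^m\ \ (0\le m<4).$$

Call a bundle *even* or *odd* if the automorphism $[-1]$ acts on it by $1$ or by $-1$. Tensoring with $\omega$ exchanges the two classes. A *flag of length $a$* in a free module $L$ is a chain $L=L^0\supseteq\dots\supseteq L^a=0$ of direct summands, with repetitions allowed.

**Theorem C.** *Let $R=\mathbb Z_{(2)}$.*

*(a) Every even bundle on $\mathcal M_R$ is uniquely a sum of indecomposables. These correspond bijectively, preserving rank, to the indecomposable bundles of slope in $[0,1/6)$ on the weighted projective line of type $(2,3,6)$ over $\mathbb F_2$. They are therefore indexed by*

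- *a rational number in $[0,1/6)$,*
- *a closed point $P$ of $\mathbb P^1_{\mathbb F_2}$,*
- *a positive integer, and*
- *a residue class modulo $w(P)$, where $w=2,3,6$ at the three rational points and $w=1$ elsewhere.*

*(b) The classification of all bundles is wild. Precisely, to each quadruple $\xi$ of flags of lengths $3,2,3,2$ in $\mathbb F_2^N$ one can attach a bundle $V_\xi$ of rank $2N$. It determines $\xi$ up to isomorphism, and it is indecomposable if $\xi$ is.*

The quadruples in (b) account for all but finitely many indecomposable representations of a wild star-shaped quiver.

### Method

Meier and Ozornova [MO] split a vector bundle on the compactified moduli stack by extending it, as a reflexive sheaf, to the larger stack of cubic curves. There it becomes a graded object, which Nakayama's lemma controls by its restriction to the added locus.

We also use reflexive extension, but to a different larger stack, a weighted blow-up. The added locus is now a divisor, so the extension is not unique. We single one out by requiring its slopes along the divisor to lie in a fixed interval. This is a variant of Langton's argument due to Chen and Sun [CS], also used in [Ch, AC]. Studying MCM modules by restriction to an exceptional curve goes back to [AV, Es, Ka].

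## 2. Weighted projective lines

A *weighted projective line* $\mathbb X$ of type $(n_1,\dots,n_s)$ over a field $k$ is the root stack of $\mathbb P^1_k$ with orders $n_i$ at distinct rational points $P_i$. It is a smooth tame Artin stack, even if the characteristic divides some $n_i$. An ordinary rational point has degree 1, and slope means $\mu=\deg/\operatorname{rk}$. Put
$$\chi=2-\sum_i(1-1/n_i),\qquad \rho=2+\sum_i(n_i-1).$$
We use the following standard facts [GL, LM, LR].

**(X1)** Vector bundles on $\mathbb X$ satisfy Krull–Schmidt and have Harder–Narasimhan (HN) filtrations. Coherent sheaves have no $H^2$. There is a line bundle $K_{\mathbb X}$ of degree $-\chi$ with $\operatorname{Ext}^1(F,F')\cong\operatorname{Hom}(F',F\otimes K_{\mathbb X})^*$.

**(X2)** If $\chi\ge0$, indecomposable bundles are semistable. If $\chi>0$, they form exactly $\rho$ orbits under tensoring with $K_{\mathbb X}$.

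**(X3)** If $\chi=0$, the semistable bundles of any given rational slope form a category equivalent to that of torsion coherent sheaves.

We need (X3) only for type $(2,3,6)$; see also [RS, KLM] for this type over arbitrary fields.

**Lemma 2.1.** *If $k$ is algebraically closed and $\chi\le0$, there are at least $|k|$ non-isomorphic semistable bundles of some fixed rank and degree.*

*Proof.* The fibre of a bundle $G$ at the $i$-th stacky point has weights $w\in\{0,\dots,n_i-1\}$, where $\mathcal O(\frac w{n_i}P_i)$ has weight $w$. Riemann–Roch says
$$h^0(G)-h^1(G)=\operatorname{rk}G+\deg G-\sum_i\sum_w w/n_i,$$
with weights counted with multiplicity. Write $\langle F,F'\rangle=\dim\operatorname{Hom}(F,F')-\dim\operatorname{Ext}^1(F,F')$.

Choose a bundle $F$, of rank $r>0$ and slope $\mu$, in which all weights occur equally often at each stacky point. A suitable sum of line bundles will do. For any $F'$, of rank $r'$ and slope $\mu'$, the bundle $\mathcal Hom(F',F)$ has the same property. Hence
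$$\langle F',F\rangle=r'r(\mu-\mu'+\chi/2).$$
In $\mathcal End(F')$ the nonzero weights are symmetric under $w\mapsto n_i-w$, and weight zero occurs at least $r'^2/n_i$ times. Hence $\langle F',F'\rangle\ge r'^2\chi/2$. If $F'\subset F$ is a subbundle with $\mu'>\mu$ and quotient $F''$, it follows that
$$\langle F',F''\rangle\le r'r(\mu-\mu')+r'(r-r')\chi/2<0.$$

The stack $\mathcal B$ of bundles with the rank, degree and weights of $F$ is smooth of dimension $-\langle F,F\rangle=-r^2\chi/2\ge0$. The stack of exact sequences $0\to F'\to F\to F''\to0$ with fixed numerical invariants has dimension
$$-\langle F',F'\rangle-\langle F'',F''\rangle-\langle F'',F'\rangle=\dim\mathcal B+\langle F',F''\rangle .$$
Only finitely many destabilising types occur on a smooth chart of $\mathcal B$ of finite type. So the semistable bundles contain a dense open subset of the chart.

Every bundle has scalar automorphisms and $\dim\mathcal B\ge0$, so each isomorphism class has positive codimension in the chart. A variety over $k$ cannot be covered by fewer than $|k|$ subvarieties of smaller dimension. ∎

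## 3. The extension theorem

Let $A$ be a complete noetherian local ring with residue field $k$. Suppose given:

- a regular algebraic stack $\mathcal Y$, proper over $A$, all of whose points have codimension at most two;
- an effective Cartier divisor $\mathbb X\subset\mathcal Y$ whose support is the closed fibre, and which is a weighted projective line over $k$.

Assume that $\mathcal N=\mathcal O(-\mathbb X)|_{\mathbb X}$ has degree $\delta>0$. Put $U=\mathcal Y\setminus\mathbb X$. Call a bundle on $\mathbb X$ *normalised* if all its HN slopes lie in $[0,\delta)$. Call a bundle on $\mathcal Y$ normalised if its restriction to $\mathbb X$ is.

**Theorem 3.1.**

*(a) Restriction is an equivalence from normalised bundles on $\mathcal Y$ to vector bundles on $U$.*

*(b) The resulting functor from bundles on $U$ to normalised bundles on $\mathbb X$ is essentially surjective and reflects isomorphisms.*

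*(c) If $\chi\ge0$, this functor is full. It therefore induces an additive bijection on isomorphism classes.*

*(d) If $\chi>0$, there are exactly $\rho\delta/\chi$ indecomposable bundles on $U$.*

*Proof.* (a) Extend a given bundle on $U$ to a coherent sheaf on $\mathcal Y$ and take the double dual. The result $\mathcal F$ is locally free, because a reflexive sheaf on a regular stack is locally free in codimension two. After twisting by a multiple of $\mathbb X$, all HN slopes of $F=\mathcal F|_{\mathbb X}$ are less than $\delta$.

Let $0\to F'\to F\to F''\to0$ separate the HN factors of slope $\ge0$ from those of slope $<0$. The kernel $\mathcal F_1$ of $\mathcal F\to F''$ is another locally free extension, and there is an exact sequence
$$0\to F''\otimes\mathcal N\to\mathcal F_1|_{\mathbb X}\to F'\to0 .$$
So the HN slopes of $\mathcal F_1|_{\mathbb X}$ are still less than $\delta$, and they are at least $\min(0,\mu_{\min}(F)+\delta)$. After finitely many such steps the extension is normalised.

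Now let $\mathcal F,\mathcal G$ be normalised, with restrictions $F,G$ to $\mathbb X$. Given a map $\mathcal F|_U\to\mathcal G|_U$, take the least $d\ge0$ for which it extends to $\mathcal F\to\mathcal G(d\mathbb X)$. If $d\ge1$, we obtain a nonzero map $F\to G\otimes\mathcal N^{-d}$. This is impossible, since the source has slopes $\ge0$ and the target has slopes $<0$. So the map extends to $\mathcal F\to\mathcal G$, necessarily uniquely.

(b) The obstructions to lifting $F$ through the infinitesimal neighbourhoods of $\mathbb X$ lie in the groups $H^2(\mathbb X,\mathcal End(F)\otimes\mathcal N^d)=0$. By Grothendieck's existence theorem for proper stacks [Ol, Theorem 1.4], the formal lift comes from a coherent sheaf on $\mathcal Y$. This sheaf is locally free along $\mathbb X$. By properness every nonempty closed substack meets $\mathbb X$, so it is locally free everywhere. For the same reason, Nakayama's lemma shows that a map of bundles is invertible if its restriction to $\mathbb X$ is.

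(c) The obstructions to lifting a map $F\to G$ lie in
$$\operatorname{Ext}^1(F,G\otimes\mathcal N^d)\cong\operatorname{Hom}(G\otimes\mathcal N^d,F\otimes K_{\mathbb X})^*,\qquad d\ge1 .$$
These groups vanish, because $G\otimes\mathcal N^d$ has slopes $\ge\delta$ and $F\otimes K_{\mathbb X}$ has slopes $<\delta-\chi\le\delta$. The formal lift algebraises by [Ol].

(d) By (c) and (X2), we must count indecomposables on $\mathbb X$ with slope in $[0,\delta)$. Choose an integer $e>0$ with $e\delta/\chi\in\mathbb Z$. By (X2), the interval $[0,e\delta)$ contains the slopes of exactly $\rho e\delta/\chi$ indecomposables. Twisting by $\mathcal N$ shows that this is $e$ times the required number. ∎

## 4. Proof of Theorem A

A complete Cohen–Macaulay local ring of finite CM type has an isolated singularity [Au2]. So we may assume that $A$ is normal. We may also assume that it is not regular. MCM modules are then the same as vector bundles on the punctured spectrum $U$.

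Let $X\to\operatorname{Spec}A$ be the minimal resolution [Li2], with canonical sheaf $K$. The intersection form on exceptional curves is negative definite, and coherent sheaves on $X$ have no $H^2$. A *cycle* is a nonzero effective exceptional divisor. A *curvette* is a prime divisor that meets the exceptional locus transversally in a single point. Since $A$ is henselian, there is one through every smooth point of that locus.

The ring $A$ is *rational* if $H^1(X,\mathcal O)=0$. In that case the following hold [Li1, §§11–14].

- The exceptional curves form a tree of transversally meeting copies of $\mathbb P^1$. Each satisfies $K\cdot E=-E^2-2\ge0$.
- A line bundle of degree zero on all exceptional curves is trivial.
- A line bundle of nonnegative degree on all exceptional curves is globally generated. In particular $K$ is globally generated, so $H^1(X,K)=0$.

We also use the classification of log terminal singularities, valid for excellent surfaces [Ko, §§2.2, 3.3]. It says that $A$ is log terminal if and only if it is rational and its dual graph is either a chain, or a star with three arms whose determinants satisfy $1/n_1+1/n_2+1/n_3>1$.

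The next three propositions therefore prove Theorem A. The first is essentially due to Lipman [Li1, §17]; we include a proof to get the cardinality.

**Proposition 4.1.** *If $A$ is not rational, it has at least $|k|$ MCM modules of rank one.*

*Proof.* By the theorem on formal functions there is a minimal cycle $Z$ with $H^1(\mathcal O_Z)\ne0$. We claim that $Z$ carries at least $|k|$ line bundles of degree zero on every component.

If $Z$ is reduced, then $\operatorname{Pic}^0(Z)$ is a smooth algebraic group of positive dimension, and the claim holds. Otherwise write $Z=Z'+E$, with $E$ a component of $Z'$. The ideal $I=\mathcal O_E(-Z')$ has square zero. Consider the boundary maps
$$\partial:H^0(\mathcal O_{Z'})\to H^1(I),\qquad \partial^\times:H^0(\mathcal O_{Z'}^\times)\to H^1(I).$$
They satisfy $\partial^\times u=(u|_E)^{-1}\partial u$, where $u|_E\in k^\times$. The image of $\partial$ is an $A$-submodule, hence a $k$-subspace, so it contains the image of $\partial^\times$. Thus $\ker(\operatorname{Pic}Z\to\operatorname{Pic}Z')=\operatorname{coker}\partial^\times$ surjects onto the nonzero vector space $\operatorname{coker}\partial=H^1(\mathcal O_Z)$. This proves the claim.

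Each such bundle extends to $X$ [Li1, §14]. Adding curvettes disjoint from $Z$, we can make the extension have degree zero on all exceptional curves. By negative definiteness, non-isomorphic line bundles of this kind stay non-isomorphic on $U$. ∎

Suppose next that $A$ is rational and its graph is a star with centre $E_0$. A chain counts as a star, with any vertex as centre. Let the $i$-th arm meet $E_0$ at $P_i$. Let its curves, numbered outwards, be $E_{i1},\dots,E_{il}$, with self-intersections $-b_1,\dots,-b_l$. Write
$$n_i/q_i=b_1-1/(b_2-1/(\cdots-1/b_l))$$
in lowest terms, so that $n_i\ge2$ is the determinant of the arm. Define $\chi$ and $\rho$ from the $n_i$, and put $\delta=-E_0^2-\sum q_i/n_i$. Negative definiteness gives $\delta>0$. By the classification above, $A$ is log terminal exactly when $\chi>0$.

**Proposition 4.2.** *In this situation, $A$ has exactly $\rho\delta/\chi$ indecomposable MCM modules if $\chi>0$. It has at least $|k|$ if $\chi\le0$.*

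*Proof.* Let $I_d\subset A$ be the ideal of functions vanishing to order at least $d$ along $E_0$. (This filtration is studied in [TW].) Taking leading terms embeds $I_d/I_{d+1}$ in $H^0(E_0,\mathcal O_{E_0}(-dE_0))$.

*Claim: for $d\ge0$, the image consists of the sections that vanish to order at least $dq_i/n_i$ at each $P_i$.*

Along an arm, the recurrence
$$z_{e+1}=b_ez_e-z_{e-1}\qquad(1\le e\le l)\tag{1}$$
gives $z_{l+1}=n_iz_1-q_iz_0$.

Let $f\in A$ have order $z_0=d$ along $E_0$ and order $z_e$ along $E_{ie}$, and put $z_{l+1}=0$. Since $\operatorname{div}(f)\cdot E_{ie}=0$, we have $b_ez_e\ge z_{e-1}+z_{e+1}$. Minus the intersection matrix of the arm has an inverse with nonnegative entries. Comparing with the case of equality gives $z_1\ge dq_i/n_i$. The leading term of $f$ vanishes to order at least $z_1$ at $P_i$.

Conversely, take a nonzero section with divisor $\sum m_PP$, where $m_{P_i}\ge dq_i/n_i$. On the $i$-th arm, solve (1) with $z_{i0}=d$ and $z_{i1}=m_{P_i}$. Then $z_{i,l+1}\ge0$. Choose a curvette $H_i$ meeting the last curve of that arm, and curvettes $H_P$ through the other points $P$ of the divisor. Then
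$$dE_0+\sum_i\Big(\sum_{e=1}^l z_{ie}E_{ie}+z_{i,l+1}H_i\Big)+\sum_{P\notin\{P_i\}}m_PH_P$$
has degree zero on every exceptional curve, so it is the divisor of a function $f$. Its non-exceptional part is effective, so $f\in A$. The leading term of $f$ is a nonzero multiple of the given section. This proves the claim.

Let $\mathbb X$ be the root stack of $E_0$ with orders $n_i$ at the $P_i$, and let $\mathcal N=\mathcal O_{E_0}(-E_0)(-\sum\frac{q_i}{n_i}P_i)$. The claim says that
$$\operatorname{gr}A=\bigoplus_{d\ge0}H^0(\mathbb X,\mathcal N^d).$$
The bundle $\mathcal N$ has degree $\delta>0$, and the stabilisers act faithfully on it. So $\operatorname{gr}A$ is finitely generated and its stack-theoretic Proj is $\mathbb X$, with $\mathcal O(1)=\mathcal N$ [AH, §2.4].

Lift homogeneous generators of $\operatorname{gr}A$ to $A$. Let $J_d$ be the ideal generated by the monomials of weight at least $d$ in these lifts. Then $I_d=J_d+I_e$ for all $e\ge d$. By Chevalley's lemma $I_e\to0$ in the adic topology, so $I_d=J_d$. Hence the Rees algebra $\bigoplus_{d\ge0}I_d$ is finitely generated.

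Its stack-theoretic Proj $\mathcal Y$ is a weighted blow-up [QR]. It is proper over $A$. It contains $\mathbb X$ as a Cartier divisor with conormal bundle $\mathcal N$ and complement $U$. It is regular because $\mathbb X$ and $U$ are.

If $\chi>0$, apply Theorem 3.1(d). If $\chi\le0$, twist the bundles of Lemma 2.1 by a power of $\mathcal N$ to normalise them. Theorem 3.1(b) then gives $|k|$ non-isomorphic MCM modules of one rank. Their indecomposable summands must fall into at least $|k|$ isomorphism classes. ∎

The remaining case uses full sheaves in the sense of Esnault [Es], and a partial version of Wunram's universal extension [Wu].

**Proposition 4.3.** *If $A$ is rational and its graph has two vertices of valency at least three, then $A$ has at least $|k|$ indecomposable MCM modules.*

*Proof.* Let $C=C_1+\dots+C_s$, with $s\ge2$, be the chain from one such vertex to the other. Choose further exceptional curves $L_1,L_2$ meeting $C_1$ and $L_3,L_4$ meeting $C_s$. Put $p_i=L_i\cap C$ and $Z=C+\sum L_i$.

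For the cycle $Z_0=2C+\sum L_i$, direct computation gives $-Z_0\cdot(Z_0+K)/2=K\cdot C$. By Riemann–Roch and rationality, the left side is the length of $H^0(\mathcal O_{Z_0})$. So $K\cdot C_e>0$ for some $e$. Reversing the chain if necessary, assume $e<s$.

*Step 1: a family of bundles.* Take four distinct lines $\ell_i\subset k^2$, and vectors $v_i\in A^2$ lifting generators of them. Let $H_i$ be a curvette meeting $L_i$, and put
$$\mathcal G=\mathcal O^2+\sum_i\mathcal O(H_i)v_i .$$
This is a vector bundle. It is globally generated, since $\mathcal G/\mathcal O^2$ has affine support and $H^1(\mathcal O)=0$.

Its restriction $G$ to $Z$ is $\mathcal O^2$ on $C$. On $L_i$ it is $\mathcal O(1)\oplus\mathcal O$, and the fibre of $\mathcal O(1)$ at $p_i$ is $\ell_i$. A map between two such bundles is constant on $C$ and respects the four lines. So $G$ is indecomposable and determines the cross-ratio of the lines.

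*Step 2: $H^1(Z,G^\vee\otimes K)=0$.* This bundle has no $H^1$ on $C$ or on any $L_i$. The values at $p_i$ of its sections on $L_i$ include $\ell_i^\perp\otimes K|_{p_i}$. By Mayer–Vietoris it suffices to show that
$$H^0(C,K|_C)\otimes(k^2)^*\longrightarrow\bigoplus_{i=1}^4\ell_i^*\otimes K|_{p_i}$$
is surjective.

The bundle $K|_C$ has nonnegative degrees, and positive degree on $C_e$. So it has a section that is nonzero at $p_1,p_2$ and vanishes on $C_{e+1},\dots,C_s$. It also has a section that is nonzero at $p_3,p_4$. Surjectivity follows, because $(k^2)^*$ maps isomorphically to both $\ell_1^*\oplus\ell_2^*$ and $\ell_3^*\oplus\ell_4^*$.

*Step 3: an extension.* Choose generators $\xi_1,\dots,\xi_r$ of the $A$-module $H^1(\mathcal G^\vee(-Z))$. Their images in $\operatorname{Ext}^1(\mathcal G,\mathcal O)$ define an extension
$$0\to\mathcal O^r\to\mathcal F\to\mathcal G\to0$$
that splits on $Z$. The bundle $\mathcal F$ is globally generated.

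Since $H^1(K)=0$, the group $H^1(\mathcal F^\vee\otimes K)$ is the cokernel of the composite
$$H^0(K)^r\xrightarrow{(\xi_i)}H^1(\mathcal G^\vee\otimes K(-Z))\to H^1(\mathcal G^\vee\otimes K).$$
The first map is onto because $K$ is globally generated and $H^2$ vanishes. The second is onto by Step 2. Thus $H^1(\mathcal F^\vee\otimes K)=0$.

*Step 4: recovering the cross-ratio.* The group $H^1(\mathcal F^\vee\otimes K)$ is Matlis dual to the first cohomology of $\mathcal F$ with supports in the exceptional locus [Li2]. Hence the MCM module $M=H^0(U,\mathcal F)$ equals $H^0(X,\mathcal F)$. As $\mathcal F$ is globally generated, it is the pullback of $M$ modulo torsion.

We have $\mathcal F|_Z\cong G\oplus\mathcal O^r$. By Krull–Schmidt on $Z$, some indecomposable summand of $M$ has torsion-free pullback restricting on $Z$ to $G$ plus a trivial bundle. That summand determines $G$, hence the cross-ratio, which takes $|k|$ values. ∎

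## 5. Pairs of flags

Fix $a,b\ge2$. Let $\mathrm{Fl}_{a,b}(\Lambda)$ be the category of finite free $\Lambda$-modules equipped with one flag of length $a$ and one of length $b$. Consider a ring $R$, an element $c\in R$ and an $R$-algebra $D$ of one of the following kinds:

1. $R$ is a discrete valuation ring, $c$ is a nonzero nonunit, and $D=R[j]$;
2. the same with $R$ complete and $D=R[[j]]$;
3. $R=\mathbb Z[1/2]$, $c=1728$, and $D=R[j]$.

On $\operatorname{Spec}D\setminus V(j,c)$ the divisors $j=0$ and $j=c$ are regular and disjoint. Let $\mathcal U$ be the root stack of orders $a$ and $b$ along them.

A vector bundle on $\mathcal U$ is a parabolic bundle [BV], that is, a bundle on the underlying scheme with a flag of subbundles along each divisor. This bundle extends uniquely across the codimension-two locus $V(j,c)$ to a projective $D$-module $P$. The module $P$ is free, by Seshadri's theorem when $D=R[j]$. The flags extend uniquely by saturation.

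Thus a bundle on $\mathcal U$ is a finite free $D$-module $P$ with flags of lengths $a$ and $b$ in the $R$-modules $P/jP$ and $P/(j-c)P$. Morphisms are the $D$-linear maps that respect both flags.

**Lemma 5.1.** *The functor $P\mapsto P/(j,c)P$ induces an additive bijection between isomorphism classes of bundles on $\mathcal U$ and isomorphism classes in $\mathrm{Fl}_{a,b}(R/c)$.*

*Proof.* The maps $GL_N(R)\to GL_N(R/c)$ are surjective. In case 3 this holds because 2 generates $(\mathbb Z/27)^\times$. So flags lift, which proves surjectivity.

Now take two objects with underlying module $D^N$, and an isomorphism $g$ between their reductions. Lifting block triangular matrices gives lifts $g_0,g_1\in GL_N(R)$ of $g$ that match the first flags and the second flags respectively. Rescaling one vector of an adapted basis by a unit congruent to 1 modulo $c$, we arrange that $\det g_0=\det g_1$.

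Then $h=g_0^{-1}g_1$ lies in $SL_N(R)$ and is congruent to 1 modulo $c$. Such a matrix is a product of conjugates of elementary matrices $e_{il}(cr)$ with $r\in R$. For local $R$ this is standard Gaussian elimination. For $\mathbb Z[1/2]$ it is Mennicke's theorem [Mn] when $N=2$, and the Bass–Milnor–Serre theorem [BMS] when $N\ge3$.

Replace each $e_{il}(cr)$ by $e_{il}(jr)$. This gives $h(j)\in SL_N(D)$ with $h(0)=1$ and $h(c)=h$. Then $g_0h(j)$ is the required isomorphism. ∎

**Theorem 5.2.** *Let $W$ be a discrete valuation ring with uniformiser $\pi$ and residue field $k$. Let $n\ge2$ and suppose $1/a+1/b+1/n\ge1$. There is an additive, rank-preserving bijection between*

- *isomorphism classes in $\mathrm{Fl}_{a,b}(W/\pi^n)$, and*
- *isomorphism classes of bundles with all HN slopes in $[0,1/n)$ on the weighted projective line of type $(a,b,n)$ over $k$.*

*Proof.* We may assume $W$ complete. Put $D=W[[j]]$ and $c=\pi^n$. The weighted blow-up of $(\pi,j)$ with weights $(1,n)$ is
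$$\Big[\big(\operatorname{Spec}D[Z,J,t]/(Zt-\pi,\ Jt^n-j)\ \setminus\ V(Z,J)\big)\big/\mathbb G_m\Big],$$
where $Z,J,t$ have weights $1,n,-1$. Its exceptional divisor $t=0$ is the weighted projective stack $\mathbb P(1,n)$, with conormal bundle of degree $1/n$.

The divisors $J=0$ and $J=Z^n$ are disjoint and extend $j=0$ and $j=c$. They meet $\mathbb P(1,n)$ transversally in two ordinary rational points. Let $\mathcal Y$ be the root stack of orders $a$ and $b$ along them.

Then $\mathcal Y$ is regular and proper over $D$. Its divisor $t=0$ is the weighted projective line of type $(a,b,n)$, with complement $\mathcal U$. Here $\delta=1/n$ and $\chi=1/a+1/b+1/n-1\ge0$. Apply Theorem 3.1(c) and Lemma 5.1. ∎

**Remark.** For $(a,b)=(3,2)$ this is a form of Birkhoff's problem on subgroups of $p^n$-bounded abelian groups. That problem was solved in [RW] for $n\le5$. Its analogue over $k[T]/T^6$ was solved in [RS] and linked to weighted projective lines in [KLM]. Schlegel [Sc] has recently announced a solution of Birkhoff's problem. I have not seen his proof and claim no priority for that problem.

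## 6. Proofs of Theorems B and C

Let $R$ be $\mathbb Z[1/2]$, $\mathbb Z_{(3)}$ or $\mathbb Z_{(2)}$. Let $\mathcal U$ be the stack of Section 5 for $D=R[j]$, $c=1728=2^6\cdot3^3$ and $(a,b)=(3,2)$.

Let $\mathcal M^\circ\subset\mathcal M_R$ be the complement of the locus $j=1728=0$. This locus has codimension two in the regular two-dimensional stack $\mathcal M_R$. By reflexive extension, $\mathcal M_R$ and $\mathcal M^\circ$ have the same vector bundles. The identities
$$j=c_4^3/\Delta,\qquad j-1728=c_6^2/\Delta$$
define a map $q:\mathcal M^\circ\to\mathcal U$.

**Lemma 6.1.** *Pullback along $q$ identifies bundles on $\mathcal U$ with even bundles on $\mathcal M_R$.*

*Proof.* It suffices to show that $q$ is a gerbe with group $\{[\pm1]\}$. The target is covered by the open set where $j(j-1728)$ is invertible and the open set where 6 is invertible. Over the first, the assertion is classical [De, §5]. Over the second, $q$ is the map
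$$[\{c_4^3-c_6^2=1728\}/\mu_{12}]\longrightarrow[\{c_4^3-c_6^2=1728\}/(\mu_3\times\mu_2)]$$
induced by $\zeta\mapsto(\zeta^4,\zeta^6)$. This homomorphism is surjective with kernel $\pm1$. ∎

**Proof of Theorem B.** Here $R/1728=\mathbb Z/27$. By Lemmas 6.1 and 5.1 and Theorem 5.2, even bundles correspond additively to normalised bundles on the weighted projective line of type $(3,2,3)$. So they decompose uniquely into indecomposables. By Theorem 3.1(d), the number of these is
$$\rho\delta/\chi=7\cdot\tfrac13\big/\tfrac16=14 .$$
Since 2 is invertible, every bundle is canonically the sum of an even bundle and an odd bundle. So there are 28 indecomposables in all. It remains to check that the 28 listed bundles are indecomposable and distinct.

Consider the curve $y^2=x^3-x$ over $\overline{\mathbb F}_3$. The automorphism $x\mapsto x+1$ acts trivially on $\omega$. For $r\le3$ it acts on the fibre of $\mathcal P_r\otimes\omega^m$ as a single Jordan block, so this bundle is indecomposable.

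The fixed line of that block is the fibre of $\omega^m$. The automorphism $(x,y)\mapsto(-x,\sqrt{-1}\,y)$ acts on $\omega$ by a primitive fourth root of unity. So the bundle determines $m$ modulo 4.

Finally, $\det(\mathcal P_r\otimes\omega^m)=\omega^{rm-r(r-1)}$, and $\omega$ has order 12 in the Picard group [FO]. For $r=1,2$ this determines $m$ modulo 3 as well. ∎

**Proof of Theorem C.** (a) Now $R/1728=\mathbb Z/64$. The same three results give the bijection, with type $(3,2,6)$ and $\delta=1/6$. Here $\chi=0$, so (X2) and (X3) index the indecomposables by a slope and an indecomposable torsion sheaf. Such a sheaf is determined by its support $P$, its length and its socle, and there are $w(P)$ possible socles.

(b) Lift the four flags of $\xi$ to $R^N$. The first two and the last two define two parabolic structures on $R[j]^N$, hence two even bundles $V_1$ and $V_2$.

Let $\mathcal D\subset\mathcal M^\circ$ be the divisor $2=0$. On it $j(j-1728)$ is invertible, so both $V_i$ restrict to $\mathcal O_{\mathcal D}^N$. The Hasse invariant trivialises $\omega|_{\mathcal D}$. Define
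$$V_\xi=\ker\big(V_1\oplus(V_2\otimes\omega)\longrightarrow\mathcal O_{\mathcal D}^N\big),$$
where the map is the difference of the two restrictions. This is a vector bundle of rank $2N$ on $\mathcal M^\circ$, hence on $\mathcal M_R$.

The bundles $V_1$ and $V_2\otimes\omega$ are the images of $V_\xi$ under the two eigenprojections of $[-1]$ on $V_\xi[1/2]$. So a map $V_\xi\to V_{\xi'}$ induces maps $f_i:V_i\to V_i'$ that agree on $\mathcal D$. These are matrices over $R[j]$ that are congruent modulo 2. Their common reduction modulo $(2,j)$ respects all four flags, so it is a map $\xi\to\xi'$.

This construction preserves composition and identities. Therefore $V_\xi\cong V_{\xi'}$ implies $\xi\cong\xi'$. An idempotent matrix over $R[j]$ has the same rank as its reduction. So a nontrivial idempotent of $V_\xi$ gives a nontrivial idempotent of $\xi$, and $V_\xi$ is indecomposable whenever $\xi$ is. ∎
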